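\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{{\bf k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\pnk}{\pr^{n_1}\times\cdots\times\pr^{n_k}}
\newcommand{\popo}{\pr^1\times\pr^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
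\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title[Betti tables in multi-projective spaces]
{The undecidability of the cone of Betti tables in multi-projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be the multi-graded coordinate ring of $\pnk$, with $k\ge2$, over any
field. We prove that no algorithm decides whether some positive multiple of a
given table is the Betti table of an $R$-module. Over an infinite field this
holds already for Cohen--Macaulay modules on finite sets of reduced points in
$\pr^2\times\pr^2$. The cone of Betti tables is not closed and depends on the
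characteristic, and for $\popo$ its closure is also undecidable. Thus the
Boij--S\"oderberg classification of Betti tables has no effective extension to
any multi-projective space with more than one factor.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the syzygies of modules on a multi-projective space $\pnk$,
including modules supported on finite sets of points. We ask which tables of
multi-graded Betti numbers can occur.

The Castelnuovo--Mumford regularity of a module bounds the degrees of its
syzygies, and its Betti table records all of them. On $\pr^n$ the possible
tables are known up to scalar multiple. By the theory conjectured by Boij and
S\"oderberg \cite{BS1} and established in \cite{EFW,ES,BS2}, they are the
non-negative rational combinations of explicit pure tables. In each finite range
of degrees they therefore span a polyhedral cone which does not depend on the
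field, and a simple algorithm tests membership in this cone. Erman \cite{Er}
showed that the semigroup of Betti tables in such a range is finitely generated.

Much less is known on a product. H\`a and Van Tuyl \cite{HVT} computed the
regularity of points in generic position in $\pnk$ and bounded it for fat
points. They observed that this invariant controls only the total degrees of the
multi-graded syzygies. Finer bounds are given in \cite{SVT}, and the resolutions
of arithmetically Cohen--Macaulay points in $\popo$ are described in
\cite{GMR,GVT}. A classification of multi-graded Betti tables up to multiple is
one of the open problems discussed in \cite{ErS}. Partial results are due to
Fl{\o}ystad \cite{Fl}, to Boij and Fl{\o}ystad \cite{BF}, and to Eisenbud and
Erman \cite{EE}, who extended to toric varieties the pairing that yields the
inequalities on $\pr^n$. To our knowledge the problem has been open for every
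product with at least two factors.

Let $R=\kk[x_{i,j}\mid 1\le i\le k,\ 0\le j\le n_i]$, with all $n_i\ge1$, carry
its standard $\Z^k$-grading. The Betti table of a finitely generated graded
module $M$ has entries $\beta_{i,D}(M)=\dim_\kk\operatorname{Tor}^R_i(M,\kk)_D$.
The {\it cone of Betti tables} $B(R)$ consists of the rational tables having a
positive multiple of the form $\beta(M)$. We write $\overline B(R)$ for the set
of limits of sequences in $B(R)$ whose terms are supported in a common finite
set.

To each finite presentation of an associative ring $\Lambda$ we attach an
explicit bigraded table $\beta_\Lambda$. On $\popo$, for every field $\kk$ and
every integer $\rho\ge1$, we prove
\[
\rho\beta_\Lambda\ \text{is a Betti table}
\iff
\text{there is a ring homomorphism }\Lambda\to\Mat_\rho(\kk).
\]
We also prove that $\beta_\Lambda\in\overline B(R)$ exactly when the relations
of $\Lambda$ can be solved in $\rho\times\rho$ matrices up to errors of rank
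$o(\rho)$ (Theorem \ref{main}).

It follows that for every field and every product with $k\ge2$,
\[
\text{membership in }B(R)\text{ is undecidable},
\qquad\text{and}\qquad B(R)\ne\overline B(R).
\]
Moreover, the cones in different characteristics are incomparable, and the
semigroup of Betti tables in a finite range of degrees need not be finitely
generated. On $\popo$ membership in $\overline B(R)$ is undecidable too
(Corollary \ref{undecidable}). On $\pr^2\times\pr^2$, over an infinite field,
our modules can be taken to be maximal Cohen--Macaulay modules over coordinate
rings of reduced points (Proposition \ref{products}).

The proof starts from the fact that the part of a resolution of a finite length
module generated in one row, or in one column, of $\Z^2$ is exact as a complex
of sheaves on $\popo$. We place the Betti numbers so that these exact complexes
force a sequence of flags in a sum of line bundles. Since the line bundles are
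chosen pairwise incomparable, the flags retain a direct sum decomposition of a
vector space. This allows us to prescribe zero blocks both in a matrix and in
its inverse, and such conditions encode any finitely presented ring.

Several ingredients come from earlier work. The use of von Staudt's
constructions with matrix entries, combined with the theorems of Slobodskoi and
Kharlampovich, follows the work of K\"uhne, Pendavingh and Yashfe on matroids
\cite{KPY,KY1,KY2}. Matching Betti numbers along rows and columns appears for
$\kk[x,y]$ in \cite{EE}, and linear resolutions of truncations on products are
studied in \cite{EES}. Our diagrams of flags were suggested by the description
of sheaves along Legendrian fronts in \cite{STZ}.

Section 1 collects what we need about linear complexes and about limits of
modules. Section 2 encodes a ring by a matrix and its inverse. In Section 3 we
define $\beta_\Lambda$ and build modules from representations. In the last
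section we recover a representation from a module and deduce the main results.

\section{Preliminaries}

The field $\kk$ is arbitrary. Rings have an identity, which homomorphisms
preserve. Let $S=\kk[x_0,x_1,y_0,y_1]$ be the bigraded coordinate ring of
$X=\popo$, and let $\cO=\cO_X$. We order $\Z^2$ componentwise and set
$\chi(d,e)=(d+1)(e+1)$. The letter $\eps$ always ranges over $\{0,1\}^2$, and
$|\eps|=\eps_1+\eps_2$. Unadorned tensor products with vector spaces are over
$\kk$.

\begin{definition}
Let $f(d,e)$ be a polynomial of degree at most one in each variable. The
{\it block} $b_j(D,f)$ with {\it corner} $D\in\Z^2$ is the table whose entry in
homological degree $j+|\eps|$ and degree $D+\eps$ is $f(D-\eps)$, and whose other
entries vanish.
\end{definition}

A table $\beta$ determines the Hilbert function
$H_\beta(E)=\sum(-1)^i\beta_{i,D}\dim S_{E-D}$. Linear extrapolation in each
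variable gives
\begin{equation}\label{hilbblock}
H_{b_j(D,f)}(E)=(-1)^jf(E)\ \text{ if }E\ge D,\qquad
H_{b_j(D,f)}(E)=0\ \text{ otherwise}.
\end{equation}
For a sheaf $\cG$ we write $\cG_{\ge D}=\bigoplus_{E\ge D}H^0(\cG(E))$.

\begin{lemma}[cf. \cite{Be,EES}]\label{beilinson}
Let $D\in\Z^2$.
\begin{enumerate}
\item[$(i)$] A bounded complex $\cC$ of quasi-coherent sheaves on $X$ is exact if
$\mathbb H^*(\cC(D-\eps))=0$ for all $\eps$.
\item[$(ii)$] Let $\cG$ be coherent with Hilbert polynomial $f$, and suppose that
no $\cG(D-\eps)$ has higher cohomology. Then $\beta(\cG_{\ge D})=b_0(D,f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal of $X\times X$ is resolved by the sheaves
$\cO(-\eps)\boxtimes\cO(-\eps)$, placed in homological degree $|\eps|$. This
gives $(i)$. In $(ii)$ it gives a resolution of $\cG$ with terms
$\bigoplus_{|\eps|=i}H^0(\cG(D-\eps))\otimes\cO(-D-\eps)$. After a twist by
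$E\ge D$ these terms have no higher cohomology, and after any other twist they
have no sections. So the corresponding complex of free modules is a minimal
resolution of $\cG_{\ge D}$.
\end{proof}

To treat the cone and its closure together, we allow real dimensions.

\begin{definition}
Let $\cR$ be a von Neumann regular $\kk$-algebra, and call a finitely generated
projective right $\cR$-module a {\it space}. We call $\cR$ a {\it rank algebra}
if spaces have a non-negative real dimension, additive on direct sums, such that
$\dim\cR=1$ and two spaces are isomorphic exactly when their dimensions agree.
\end{definition}

Kernels, images and cokernels of maps of spaces are spaces, and short exact
sequences of spaces split \cite[Chapters 1 and 2]{Go}. The usual dimension
counts of linear algebra are therefore valid. In particular, if a product of
elements of $\cR$ is a unit, then so is each factor.

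\begin{example}\label{ultra}
The algebra $\Mat_\rho(\kk)$ is a rank algebra. The functor
$V\mapsto\Hom(\kk^\rho,V)$ identifies finite-dimensional vector spaces with its
spaces, and divides dimensions by $\rho$.

Now take positive integers $\rho_\nu$ and a non-principal ultrafilter $\omega$
on $\N$. Call a sequence of linear maps $g_\nu$ negligible if
$\lim_\omega\rk(g_\nu)/\rho_\nu=0$. The quotient $\cR_\omega$ of
$\prod\Mat_{\rho_\nu}(\kk)$ by the negligible sequences is regular. For vector
spaces $V_\nu$ of dimension $O(\rho_\nu)$, the quotient of
$\prod\Hom(\kk^{\rho_\nu},V_\nu)$ by the negligible sequences is a space, to which
we give the dimension $\lim_\omega\dim(V_\nu)/\rho_\nu$. This functor is exact.
Every space is the image of a matrix over $\cR_\omega$, so it arises in this way
and its dimension is the limit of the normalized ranks. Sequences with the same
limit dimension differ by negligible summands. Hence $\cR_\omega$ is a rank
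algebra.
\end{example}

Only the first example is needed for the results on $B(R)$.

Fix a rank algebra $\cR$. An {\it $S$-module over $\cR$} is a bigraded
$S\otimes\cR$-module $M$, with degrees bounded below, whose graded pieces are
spaces. The surjection $M\to M\otimes_S\kk$ splits over $\cR$. So the usual
construction gives an $\cR$-linear minimal resolution with terms
$\bigoplus_D\operatorname{Tor}_i^S(M,\kk)_D\otimes S(-D)$. The dimensions of these
Tor spaces form the Betti table of $M$.

In this setting, sheaves are quasi-coherent sheaves on $X$ with an action of
$\cR$, and maps are $\cR$-linear. A sheaf is {\it trivial} if it is $W\otimes\cO$
for a space $W$. Direct summands and extensions of trivial sheaves are trivial,
the latter because $H^1(\cO)=0$. A sheaf $\cG$ has {\it Hilbert polynomial} $f$
if, for $E\gg0$, the sheaf $\cG(E)$ has no higher cohomology and $H^0(\cG(E))$ is
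a space of dimension $f(E)$. Hilbert polynomials add in extensions, and an
inclusion of sheaves with the same Hilbert polynomial is an equality.

A {\it linear complex} with corner $D$ and polynomial $f$ is a complex with
terms $\bigoplus_{|\eps|=i}A_\eps\otimes\cO(-D-\eps)$ in homological degrees
$i=0,1,2$, where $\dim A_\eps=f(D-\eps)$. If it resolves a sheaf, that sheaf has
Hilbert polynomial $f$, by \eqref{hilbblock}.

\begin{lemma}\label{growth}
Let $U$ be a space and $d\ge1$. Let $A'\subseteq U\otimes\kk[x_0,x_1]_{d-1}$ and
$A\subseteq U\otimes\kk[x_0,x_1]_d$ be subspaces of dimensions $sd$ and $s(d+1)$,
with $x_0A'+x_1A'\subseteq A$. Then $A'=U_0\otimes\kk[x_0,x_1]_{d-1}$ and
$A=U_0\otimes\kk[x_0,x_1]_d$ for a subspace $U_0\subseteq U$ of dimension $s$.
\end{lemma}

\begin{proof}
Set $x_0=1$ and $x_1=x$. Let $U_i$ be the space of coefficients of $x^i$ in the
elements of $A'$ of degree at most $i$, and define $V_i$ in the same way for $A$.
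Then $V_i\supseteq U_i+U_{i-1}$. For $0\le j<d$ this gives
\[
\dim A\ge\sum_{i=0}^{j}\dim U_i+\sum_{i=j+1}^{d}\dim U_{i-1}=\dim A'+\dim U_j .
\]
So $\dim U_j\le s$, and equality holds for all $j$ because $\dim A'=sd$. Then
$V_0,\ldots,V_d$ also have dimension $s$, and $A'$ consists of all elements of
$A$ of degree less than $d$. Starting from $U_0\subseteq A'$, induction gives
$x^iU_0\subseteq A'$ for $i<d$, and $x^dU_0\subseteq A$. Now compare dimensions.
\end{proof}

\begin{lemma}\label{trivial}
Let $\cA\to W\otimes\cO\to\cB\to\cA[1]$ be a distinguished triangle, where $\cA$
and $\cB$ are linear complexes with corners $D$ and $D'$, and $(1,1)\le D\le D'$.
If $\cA$ has polynomial $r\chi$, then $\cA$ and $\cB$ resolve trivial sheaves.
\end{lemma}

\begin{proof}
The only summand of $\cA(D-\eps)$ with cohomology is $A_\eps\otimes\cO(-2\eps)$.
Hence the hypercohomology of $\cA(D-\eps)$ is $A_\eps$, in degree zero. The
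summand of $\cB(D-\eps)$ indexed by $\eps'$ has no cohomology below degree
$|\eps'|$, since $D\le D'$. Hence $\mathbb H^{-1}(\cB(D-\eps))=0$. We obtain
subspaces $A_\eps\subseteq W\otimes S_{D-\eps}$ of dimension $r\dim S_{D-\eps}$,
compatible with multiplication by the variables.

Lemma \ref{growth}, applied in the $x$ variables and then in the $y$ variables,
gives $L\subseteq W$ with $A_\eps=L\otimes S_{D-\eps}$ for all $\eps$. The map
$\cA\to W\otimes\cO$ factors through $H_0(\cA)$, which is a quotient of
$A_{(0,0)}\otimes\cO(-D)$. It therefore factors through $L\otimes\cO$. By Lemma
\ref{beilinson}$(i)$, $\cA\to L\otimes\cO$ is a quasi-isomorphism, and so
$\cB\simeq(W/L)\otimes\cO$.
\end{proof}

\section{Encoding a ring by a matrix and its inverse}

From now on $\Lambda$ is a quotient of a free associative ring over $\Z$, given by
finitely many generators and relations.

\begin{definition}
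A {\it pattern} of size $n$ is a pair of sets $Z,Z'\subseteq\{1,\ldots,n\}^2$. A
{\it solution} in a ring is a pair of mutually inverse $n\times n$ matrices
$\Phi,\Psi$ such that $\Phi$ vanishes on $Z$ and $\Psi$ vanishes on $Z'$. A
{\it marked pattern} also lists entries of $\Psi$ which are required to be units.
A pattern, marked or not, {\it encodes} $\Lambda$ if it has a solution in
$\Lambda$, and every rank algebra in which it has a solution receives a
homomorphism from $\Lambda$.
\end{definition}

The first step is von Staudt's construction (cf. \cite{KPY}).

\begin{lemma}\label{staudt}
One can compute a marked pattern that encodes $\Lambda$.
\end{lemma}

\begin{proof}
Let $P$ be a matrix with three rows and $Q$ a matrix with three columns. Consider
\[
\Phi=\begin{pmatrix}I&0&0\\-P&I_3&0\\0&-Q&I\end{pmatrix},\qquad
\Psi=\begin{pmatrix}I&0&0\\P&I_3&0\\QP&Q&I\end{pmatrix}.
\]
Prescribe the zeros shown, including those in the identity blocks. The diagonal
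entries of any solution are units. Scaling the rows of $\Phi$ puts it in the
displayed form, without changing which entries are zero or units. So a marked
pattern can require chosen entries of $P$ and $Q$ to be zero or units, and chosen
entries of $QP$ to vanish. We call the columns of $P$ points and the rows of $Q$
lines. A line passes through a point if their product is zero. Below, $\bullet$
stands for a unit and $*$ for an arbitrary entry.

After adding generators, we may present $\Lambda$ by $z_1,\ldots,z_g$, the
relation $z_1=1$, and relations $z_c=z_bz_a$ and $z_c=z_a+z_b$. We include
$z_a=z_1z_a$ and $z_a=z_az_1$ for all $a$. Introduce points
$p_a=(\bullet,*,0)$, $q_a=(0,\bullet,*)$ and $r_a=(\bullet,0,*)$, and require the
starred entries of $p_1$ and $q_1$ to be units. We may scale points on the right,
lines on the left, and the three coordinates. Thus we may assume that
\[
p_a=(1,u_a,0),\quad q_a=(0,1,-v_a),\quad r_a=(1,0,w_a),\quad u_1=v_1=1 .
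\]

For a relation $z_c=z_bz_a$, introduce a line $(*,*,\bullet)$ through
$p_a,q_b,r_c$. It exists exactly when $w_c=v_bu_a$. In particular $u_a=v_a=w_a$.
For a relation $z_c=z_a+z_b$, introduce a point $s=(\bullet,*,*)$, a line
$(*,\bullet,0)$ through $p_a,s$, a line $(*,0,\bullet)$ through $r_b,s$, and a
line $(*,\bullet,*)$ through $q_1,p_c,s$. After scaling, $s=(1,u_a,u_b)$ and the
last line is $(-u_c,1,1)$. So these exist exactly when $u_c=u_a+u_b$. Hence a
solution gives a homomorphism $z_a\mapsto u_a$, and $u_a=v_a=w_a=z_a$ gives a
solution in $\Lambda$.
\end{proof}

We now show that the marks can be replaced by zeros.

\begin{proposition}\label{pattern}
One can compute an unmarked pattern that encodes $\Lambda$.
\end{proposition}

\begin{proof}
Let $(v_\mu,u_\mu)$, $1\le\mu\le s$, be the marked positions in Lemma
\ref{staudt}, and let $N,N^{-1}$ be a solution in $\Lambda$. Let $\iota$ be the
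matrix with $s$ columns whose only non-zero entries are $1$'s at the positions
$(u_\mu,\mu)$. Let $\pi$ be the matrix with $s$ rows whose only non-zero entries
are $-((N^{-1})_{v_\mu u_\mu})^{-1}$ at the positions $(\mu,v_\mu)$. Then
$T=-\pi N^{-1}\iota$ has $1$'s on its diagonal. The matrices
\[
\Phi=\begin{pmatrix}N&0&\iota&0\\0&I&I&I\\\pi&I&0&0\\0&I&0&I\end{pmatrix},\qquad
\Psi=\begin{pmatrix}
N^{-1}&-N^{-1}\iota&0&N^{-1}\iota\\
-\pi N^{-1}&-T&I&T\\
0&I&0&-I\\
\pi N^{-1}&T&-I&I-T\end{pmatrix}
\]
are mutually inverse. Number their blocks from $0$ to $3$. The new pattern
prescribes the old zeros in $\Phi_{00}$ and $\Psi_{00}$, the blocks shown as $0$,
the off-diagonal zeros of the blocks shown as $\pm I$, the stated zeros of $\iota$
and $\pi$, and zeros on the diagonal of $\Psi_{33}$. It has a solution in
$\Lambda$.

Now let $\Phi,\Psi$ be any solution in a rank algebra. The $(0,0)$ blocks of
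$\Phi\Psi$ and $\Psi\Phi$ show that $\Phi_{00}$ and $\Psi_{00}$ are inverse. Fix
$\mu$, and for $i,j\ge1$ let $\phi_{ij},\psi_{ij}$ be the $\mu$th diagonal entries
of $\Phi_{ij},\Psi_{ij}$. The blocks $(2,2)$ and $(3,3)$ of $\Phi\Psi$ and the
block $(1,1)$ of $\Psi\Phi$ give
\[
\phi_{21}\psi_{12}=1,\qquad\phi_{31}\psi_{13}=1,\qquad
\psi_{11}\phi_{11}+\psi_{12}\phi_{21}+\psi_{13}\phi_{31}=1 .
\]
One-sided inverses are two-sided, so $\psi_{11}\phi_{11}=-1$, and
$\phi_{21}\psi_{11}$ is a unit. The blocks $(0,1)$ and $(2,1)$ of $\Phi\Psi$ give
$\Phi_{21}\Psi_{11}=\Phi_{20}\Psi_{00}\Phi_{02}\Psi_{21}$. Hence
\[
\phi_{21}\psi_{11}=(\Phi_{20})_{\mu v_\mu}(\Psi_{00})_{v_\mu u_\mu}
(\Phi_{02})_{u_\mu\mu}\,\psi_{21},
\]
and $(\Psi_{00})_{v_\mu u_\mu}$ is a unit. So $\Phi_{00},\Psi_{00}$ solve the
marked pattern.
\end{proof}

Fix this pattern $(Z,Z')$, let $n$ be its size, and put $m=2n$. Set
$J_-=\{1,\ldots,n\}$ and $J_+=\{n+1,\ldots,m\}$. Let $\cJ$ be the list of sets
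\[
\{j\}\cup\{n+i\mid(i,j)\notin Z\},\qquad
\{n+j\}\cup\{i\mid(i,j)\notin Z'\}\qquad(1\le j\le n).
\]
For a direct sum $W=\bigoplus_{i=1}^mW_i$ we write $W_J=\bigoplus_{i\in J}W_i$.

\begin{remark}\label{graph}
Let the $W_i$ be spaces of dimension $1$, identified with $\cR$. A common
complement $G$ of $W_{J_-}$ and $W_{J_+}$ is the graph of an invertible matrix
$\Phi\colon W_{J_-}\to W_{J_+}$. For $J\in\cJ$, the space $G\cap W_J$ is isomorphic
to the common kernel of those entries in one column of $\Phi$ or $\Phi^{-1}$ that
are required to vanish. Thus $\Phi,\Phi^{-1}$ solve the pattern if and only if
$\dim(G\cap W_J)\ge1$ for all $J\in\cJ$.
\end{remark}

\section{The Betti table of a finitely presented ring}

We first describe a sequence of operations on flags, and then draw it in $\Z^2$.

\begin{definition}
A {\it word} is a finite sequence of letters, each carrying a polynomial. We think
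of its first letter as the bottom one. There are three {\it moves}. A {\it split}
replaces a letter by two whose polynomials have the same sum, a {\it merge} is the
reverse of a split, and a {\it swap} exchanges two adjacent letters.

A {\it run} of a sequence of moves on a sheaf $\cF$ assigns to each word a flag of
subsheaves from $0$ to $\cF$, whose successive quotients have the polynomials of
the letters as their Hilbert polynomials. A split must insert one member, and a
merge must delete one. A swap must replace the middle one of three consecutive
members $\cA\subseteq\cB\subseteq\cC$ by a sheaf $\cB'$ with
$\cC/\cA=\cB/\cA\oplus\cB'/\cA$.
\end{definition}

Put $c_0=(0,0)$ and $p_0=m\chi$. For $1\le i\le m$ put
\[
c_i=(2i,\,2(m+1-i)),\qquad p_i(E)=\dim S_{c_i}\cdot\chi(E-c_i).
\]
We use letters $\sP_i$, $\sK_i$ $(i\ge1)$ and $\sT^r$, with polynomials $p_i$,
$p_i-\chi$ and $r\chi$. Here $\sT^r$ is a single letter.

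Suppose that a word begins with $\sK_1,\ldots,\sK_m$ in some order, followed by a
letter $\sT^r$. To {\it shuffle} is to bring each $\sK_i$ in turn to the bottom by
swaps. To {\it test} a set $J\subseteq\{1,\ldots,m\}$ is to bring the $\sK_i$ with
$i\in J$ to the bottom by swaps, to swap $\sT^r$ down past the other $\sK_i$ and
back up again, and then to shuffle.

Starting from the word $\sP_1\cdots\sP_m\sP_0$, we make the following moves.
\begin{enumerate}
\item Split each $\sP_i$ with $i\ge1$ into $\sK_i\sT^1$. For $i=2,\ldots,m$, swap
$\sK_i$ down past the letters $\sT^1$ below it. Merge the letters $\sT^1$ into
$\sT^m$, and shuffle.
\item Split $\sT^m$ into $\sT^n\sT^n$, test $J_-$, and swap the two letters $\sT^n$.
\item For each $J\in\cJ$, split the lower $\sT^n$ into $\sT^1\sT^{n-1}$, test $J$,
and merge these two letters again.
\item Swap the two letters $\sT^n$, test $J_+$, and merge them into $\sT^m$.
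\item Merge the $\sK_i$ into one letter $\sK$, and make the three swaps
\[
\sK\sT^m\sP_0\to\sK\sP_0\sT^m\to\sK\sT^m\sP_0\to\sT^m\sK\sP_0 .
\]
Merge $\sK\sP_0$, and split the result into $\sP_m\cdots\sP_1$.
\end{enumerate}
The letters of the last word have polynomials $p_0,p_m,\ldots,p_1$.

We draw the letters on horizontal segments, called {\it strands}, whose heights
increase along each word. Put $d_t=2m+2t$. The strand of the letter $\sP_i$ of the
initial word begins in the column of $c_i$. The $t$th move takes place in column
$d_t$. In a split or merge, the strands of the old letters end there and strands
for the new letters begin. In a swap, the strand of the upper letter ends, a new
strand for this letter begins, and the other strand continues. New strands are
placed at heights not used before, below all old letters involved in the move and
above the letters preceding them. This is possible with rational heights, which we
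then replace by even integers greater than $2m$ in the same order.

After the last move, the remaining strands end one at a time, from bottom to top,
in the next $m+1$ columns $d_t$. Let $c_i'$ be the point in the row of $c_i$ and in
the column where the remaining strand with polynomial $p_i$ ends.

\begin{definition}
For a strand $\sigma$, let $\sigma^-$ and $\sigma^+$ be its left and right ends, and
let $f_\sigma$ be the polynomial of its letter. We set
\[
\beta_\Lambda=\sum_{i=0}^m\bigl(b_0(c_i,p_i)+b_1(c_i',p_i)\bigr)
+\sum_\sigma\bigl(b_1(\sigma^-,f_\sigma)+b_2(\sigma^+,f_\sigma)\bigr).
\]
\end{definition}

This table is computable from the presentation of $\Lambda$ and does not depend on
$\kk$. Its corners are distinct and have even coordinates, so no two blocks share a
degree. In each row and each column, the polynomials of the blocks $b_j$, taken with
signs $(-1)^j$, add up to zero. By \eqref{hilbblock},
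\begin{equation}\label{finite}
H_{\beta_\Lambda}\ \text{has finite support}.
\end{equation}

We also need a perturbed table. Given integers $\rho\ge1$ and $0\le\ell_J\le\rho$
for $J\in\cJ$, multiply all polynomials by $\rho$, except that the letters
$\sT^1,\sT^{n-1}$ created for $J$ in step (3) receive $\ell_J\chi$ and$(n\rho-\ell_J)\chi$. Call the resulting table $\beta(\rho,\ell)$. It depends
linearly on $(\rho,\ell)$, and it equals $\rho\beta_\Lambda$ when all
$\ell_J=\rho$.

\begin{proposition}\label{construct}
Let $W_1,\ldots,W_m$ be $\kk$-vector spaces of dimension $\rho$. Suppose that
$W_{J_-}$ and $W_{J_+}$ have a common complement $G$ with
$\dim(G\cap W_J)\ge\ell_J$ for all $J\in\cJ$. Then $\beta(\rho,\ell)$ is the Betti
table of an $S$-module of finite length, whose grading refines to the monomial
$\N^4$-grading.
\end{proposition}

\begin{proof}
Put $\cP_0=W\otimes\cO$, and $\cP_i=W_i\otimes S_{c_i}\otimes\cO(-c_i)$ for
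$i\ge1$. Let $\cK_i$ be the kernel of the evaluation map
$\cP_i\to W_i\otimes\cO$. The sum of these maps is a surjection
$\varphi\colon\cP=\bigoplus_{i\ge1}\cP_i\to\cP_0$ with kernel
$\cK=\bigoplus\cK_i$. We use the notation $\cP_J,\cK_J$ as for $W$.

We construct a run on $\cF=\cP\oplus\cP_0$. The initial flag consists of the
partial sums of $\cP_1,\ldots,\cP_m,\cP_0$. In step (1), and in all swaps among the
$\sK_i$, we use direct sums of the $\cK_i$ and $\cP_i$. In steps (2), (3) and (4),
the new members between $\cK$ and $\cP$ are $\varphi^{-1}(L\otimes\cO)$. Here $L$
is successively $W_{J_-}$, then $G$, then subspaces of $G\cap W_J$ of dimension
$\ell_J$, and finally $W_{J_+}$.

Whenever $J$ is tested we have $L\subseteq W_J$. So
$\varphi^{-1}(L\otimes\cO)=\cE\oplus\cK_{J^c}$ with $\cE\subseteq\cP_J$, and the
members $\cE\oplus\cK_{J'}$ with $J'\subseteq J^c$ carry out the test. In the three
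swaps of step (5), the new members are the graph of $\varphi$, then
$\cK\oplus\cP_0$, and then $\cP_0$. The last flag consists of the partial sums of
$\cP_0,\cP_m,\ldots,\cP_1$.

Each strand $\sigma$ now carries a sheaf $\cG_\sigma$, which is an iterated extension
of trivial sheaves and of the $\cP_i$ and $\cK_i$. Thus $\cG_\sigma(E)$ has no higher
cohomology for $E\ge(2m,2m)$.

Let $\cN^t_e$ be the member of the flag after the $t$th move that is formed by the
strands of height at most $e$. In the last $m+1$ columns we use the same definition,
keeping the last flag and regarding the letter whose strand ends as lowered to the row
of $c_i'$. Always $\cN^{t-1}_e\subseteq\cN^t_e$. Let
$F=\bigoplus_{i=0}^m(\cP_i)_{\ge c_i}$, a free module. Define submodules
\[
N^0=\bigoplus_{i=0}^m(\cP_i)_{\ge\sigma_i^-},\qquad
N^t=N^{t-1}+\bigoplus_{d\ge d_t,\ e\in\Z}H^0(\cN^t_e(d,e)),
\]
where $\sigma_i$ is the initial strand of $\sP_i$. Let $M$ be the quotient of $F$ by
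the last $N^t$.

By the vanishing of higher cohomology, the part of $N^t/N^{t-1}$ in degree $(d,e)$ is
$H^0((\cN^t_e/\cN^{t-1}_e)(d,e))$ for $d\ge d_t$. It is zero for $d<d_t$. Hence
$N^t/N^{t-1}$ is the cokernel of an injection $Y^+\to Y^-$. The module $Y^+$ is
filtered by the $(\cG_\sigma)_{\ge\sigma^+}$ for the strands ending in column $d_t$,
and $Y^-$ is filtered by the $(\cG_\sigma)_{\ge\sigma^-}$ for those beginning there.
For a swap this uses the isomorphism $\cB'/\cA\cong\cC/\cB$. In the last $m+1$
columns we have instead $Y^-=(\cP_i)_{\ge c_i'}$.

Lemma \ref{beilinson}$(ii)$ applies to all these truncations, and their Betti numbers
lie in disjoint sets of degrees. The long exact sequences for Tor therefore give
$\beta(M)=\beta(\rho,\ell)$. By construction $M_{(d,e)}=0$ when $d$ or $e$ is large.
If $W$ is placed in degree $0\in\N^4$, then $\varphi$ and all members of the flags
are $\N^4$-graded, and so is $M$.
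\end{proof}

\section{Recovering a representation from a Betti table}

Until the end of Proposition \ref{recover}, $\cR$ is a rank algebra and $M$ is an
$S$-module over $\cR$ with Betti table $\beta_\Lambda$. Let $F_\bullet$ be its
minimal resolution, and let $\cF=\widetilde F_0$. The summands of $F_\bullet$
generated in degrees at most a given one form a subcomplex. So each row, column or
block determines a subquotient of $\widetilde F_\bullet$. The subquotient for
$b_j(D,f)$ is a linear complex with corner $D$ and polynomial $f$, shifted by $[j]$.

\begin{lemma}\label{strands}
The linear complexes at the two ends of a strand $\sigma$ represent the same object
$\cG_\sigma$ of the derived category, and a swap preserves the object attached to each
letter. Moreover:
\begin{enumerate}
\item[$(i)$] The object of the initial letter $\sP_i$ is the summand
$\cP_i=V_i\otimes\cO(-c_i)$ of $\cF$.
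\item[$(ii)$] The object of every letter $\sT^r$ is a trivial sheaf.
\item[$(iii)$] The object of $\sK_i$ is a sheaf with no non-zero map to $\cP_j$ for
$j\notin\{0,i\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of $F_\bullet$ generated in $x$-degree $d$ is
$\kk[x_0,x_1](-d)\otimes C$, where $C$ is the part of
$F_\bullet/(x_0,x_1)F_\bullet$ of $x$-degree $d$. The homology of $C$ is part of
$\operatorname{Tor}^{\kk[x_0,x_1]}(M,\kk)$, so it vanishes in large $y$-degrees by
\eqref{finite}. Hence each column of $\widetilde F_\bullet$ is exact. Likewise each
row is exact.

The two rows occupied by the blocks of a strand contain no other blocks, which proves
the first assertion. The same argument applies to the columns of a swap, to the
columns of $c_i$, and to the rows and columns of $c_0'$. This proves the assertion
about swaps and $(i)$, and it shows that the object of the last letter $\sT^m$ is
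$\cP_0$. The columns of a split or merge contain three blocks. Their exactness gives a
triangle
\[
\cG'\longrightarrow\cG\longrightarrow\cG''\longrightarrow\cG'[1],
\]
where $\cG$ belongs to the single letter and $\cG',\cG''$ belong to the lower and upper
letters of the pair. The last two are represented by linear complexes whose corners lie
in the same column, that of $\cG'$ being lower.

We prove $(ii)$ by going backwards through the moves. If two letters $\sT^r,\sT^{r'}$
merge into a letter with trivial object, then their objects are trivial by Lemma
\ref{trivial}. If a letter splits into two with trivial objects, then its object is an
extension of trivial sheaves, and so is trivial.

For $(iii)$, the split of $\sP_i$ gives a triangle
$\cG'\to\cP_i\to U\otimes\cO\to\cG'[1]$. The linear complex $\cG'$ has no homology in
negative homological degrees. So $\cP_i\to U\otimes\cO$ is onto, and $\cG'$ is its
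kernel. Now $\Hom(\cP_i,\cP_j)=0$ because $c_i$ and $c_j$ are incomparable. Also
$H^1(\cP_j)=0$ because both coordinates of $c_j$ are positive. Therefore
$\Hom(\cG',\cP_j)=0$.
\end{proof}

\begin{lemma}\label{run}
There is a run of steps $(1)$--$(4)$ on $\cF$ whose successive quotients are isomorphic
to the sheaves $\cG_\sigma$. The member $\cP$ formed by all letters other than $\sP_0$
is isomorphic to $\bigoplus_{i\ge1}\cP_i$.
\end{lemma}

\begin{proof}
Let $t$ be $0$ or the number of a move in these steps, and let $e\ge2m$ be even. Let
$\cQ^t_e$ be the subcomplex of $\widetilde F_\bullet$ generated in degrees at most
$(d_t+1,e+1)$. Then $\cQ^t_{2m}=\cF$, and $\cQ^t_e$ is exact for $e\gg0$. If $e$ is the
height of a strand $\sigma$ of the word after the $t$th move, then
$\cQ^t_e/\cQ^t_{e-2}\simeq\cG_\sigma[1]$. For all other $e>2m$ this quotient is exact.

By Lemma \ref{strands} these $\cG_\sigma$ are sheaves. Descending induction on $e$ shows
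that $\cQ^t_e$ has homology only in degree zero, and that
$H_0(\cQ^t_{e-2})\to H_0(\cQ^t_e)$ is onto with kernel $\cG_\sigma$ or $0$. So the
sheaves $\cN^t_e=\ker(\cF\to H_0(\cQ^t_e))$ form a flag with the stated quotients.

If $e$ is less than the heights of all corners in column $d_t$, or at least as large as
all of them, then $\cQ^{t-1}_e\to\cQ^t_e$ is a quasi-isomorphism. Then
$\cN^{t-1}_e=\cN^t_e$. Hence a split inserts one member, a merge deletes one, and a swap
replaces one member $\cB$, lying between $\cA$ and $\cC$, by another member $\cB'$. In
the case of a swap, let $h$ be the height of the continuing strand. There is no block at
$(d_t,h)$, so
\[
\cQ^t_h/\cQ^{t-1}_{h-2}=\cQ^{t-1}_h/\cQ^{t-1}_{h-2}\ \oplus\
\cQ^t_{h-2}/\cQ^{t-1}_{h-2}.
\]
Taking $H_1$ gives $\cC/\cA=\cB/\cA\oplus\cB'/\cA$.

The block at the left end of the initial strand of $\sP_0$ has non-zero entries only in
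$x$-degree $0$. Its image in $\cF$ therefore lies in $\cP_0$, and $\cF=\cP+\cP_0$. The
surjection $\cP_0\to\cF/\cP$ is a map between trivial sheaves with the same Hilbert
polynomial, so it is an isomorphism. Thus $\cP\cong\cF/\cP_0$.
\end{proof}

\begin{proposition}\label{recover}
There is a ring homomorphism $\Lambda\to\cR$.
\end{proposition}

\begin{proof}
Take the run of Lemma \ref{run}, and identify $\cP$ with $\bigoplus_{i\ge1}\cP_i$. No
trivial sheaf has a non-zero map to $\cP$. Together with Lemma \ref{strands}$(iii)$,
this gives the following fact.
\begin{itemize}
\item[$(*)$] A member formed by letters $\sK_i$ with $i\in J$, and possibly letters
$\sT^r$, lies in $\cP_J$.
\end{itemize}

Consider a shuffle, and let $\cK'$ be the member formed by all the $\sK_i$. It stays
fixed during the shuffle. When $\sK_i$ is at the bottom, it gives a subsheaf
$\cK_i'\subseteq\cK'\cap\cP_i$ with Hilbert polynomial $p_i-\chi$. Comparing Hilbert
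polynomials gives $\cK'=\bigoplus\cK_i'$.

Write $\cK=\bigoplus\cK_i$ for this decomposition at the end of step (1). The sheaf
$\cP/\cK$ is trivial, so its summands are $\cP_i/\cK_i=W_i\otimes\cO$, where
$\dim W_i=1$. Put $W=\bigoplus W_i$. A member formed by $\cK$ and some letters $\sT^r$
is the preimage $\cE_L\subseteq\cP$ of $L\otimes\cO$ for a subspace $L\subseteq W$.

Suppose that a test of $J$ begins with the consecutive members $\cK\subseteq\cE_L$. We
claim that $L\subseteq W_J$, and that the test ends with the same two members.

Once the $\sK_i$ with $i\in J$ are at the bottom, they form the member $\cK_J$, by
$(*)$ and a comparison of Hilbert polynomials. After $\sT^r$ has been swapped down to
them, they form together with it a member $\cB'$. The definition of a swap, applied
repeatedly, gives $\cB'+\cK=\cE_L$. By $(*)$ we have $\cB'\subseteq\cP_J$, and so
$L\subseteq W_J$.

The members $\cK_J$ and $\cE_L$ stay fixed while $\sT^r$ moves down and up. So the
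member $\cK'=\bigoplus\cK_i'$ of the concluding shuffle lies between them. For $i\in J$
we get $\cK_i\subseteq\cK'\cap\cP_i=\cK_i'$. For $i\notin J$ we get
$\cK_i'\subseteq\cE_L\cap\cP_i=\cK_i$, since $L\cap W_i=0$. The Hilbert polynomials
agree, so $\cK'=\cK$. This proves the claim.

By induction the claim applies to every test. The test in step (2) shows that the lower
letter $\sT^n$ corresponds to $W_{J_-}$. The next swap replaces this subspace by a
complement $G$. For each $J\in\cJ$, step (3) produces a subspace of $G\cap W_J$ of
dimension $1$. Step (4) produces a complement of $G$ and shows that it is $W_{J_+}$. By
Remark \ref{graph} the pattern has a solution in $\cR$, and Proposition \ref{pattern}
gives the homomorphism.
\end{proof}

An {\it approximate representation} of $\Lambda$ over $\kk$ is a sequence of assignments
of $\rho_\nu\times\rho_\nu$ matrices to the generators, with $\rho_\nu\ge1$, such that
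the rank of each defining relation, divided by $\rho_\nu$, tends to zero. Such a
sequence gives a homomorphism from $\Lambda$ to the algebra $\cR_\omega$ of Example
\ref{ultra}. Conversely, such a homomorphism gives an approximate representation after
passing to a subsequence.

\begin{theorem}\label{main}
Let $\Lambda$ be a finitely presented ring, and let $\kk$ be any field.
\begin{enumerate}
\item[$(i)$] For an integer $\rho\ge1$, the table $\rho\beta_\Lambda$ is the Betti table
of an $S$-module if and only if there is a homomorphism $\Lambda\to\Mat_\rho(\kk)$. Any
such module has finite length.
\item[$(ii)$] We have $\beta_\Lambda\in\overline B(S)$ if and only if $\Lambda$ has an
approximate representation over $\kk$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a solution $\Phi,\Psi$ of the pattern in $\Lambda$.

For $(i)$, a homomorphism to $\Mat_\rho(\kk)$ carries it to a solution there. Remark
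\ref{graph} and Proposition \ref{construct} then give the module. Conversely, by Example
\ref{ultra}, a module with table $\rho\beta_\Lambda$ gives an $S$-module over
$\Mat_\rho(\kk)$ with table $\beta_\Lambda$, and Proposition \ref{recover} applies. The
length is finite by \eqref{finite}.

For $(ii)$, suppose that an approximate representation is given. Lift the entries of
$\Phi,\Psi$ to the free ring, lifting $0$ to $0$, and evaluate them. We get block
matrices $\Phi_\nu,\Psi_\nu$ with the prescribed zeros and with
$\rk(\Phi_\nu\Psi_\nu-I)=o(\rho_\nu)$. Choose invertible $\Phi_\nu'$ with
$\rk(\Phi_\nu'-\Phi_\nu)=o(\rho_\nu)$. Then also
$\rk((\Phi_\nu')^{-1}-\Psi_\nu)=o(\rho_\nu)$. As in Remark \ref{graph}, the graph $G$ of
$\Phi_\nu'$ satisfies $\ell_{J,\nu}:=\dim(G\cap W_J)=\rho_\nu-o(\rho_\nu)$ for
$J\in\cJ$. By Proposition \ref{construct}, the tables
$\beta(\rho_\nu,\ell_\nu)/\rho_\nu$ lie in $B(S)$. They are supported in a common finite
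set and converge to $\beta_\Lambda$.

Conversely, if $\beta_\Lambda\in\overline B(S)$, then we can write
$\beta_\Lambda=\lim\beta(M_\nu)/\rho_\nu$ with positive integers $\rho_\nu$ and with all
tables supported in one finite set. Each graded piece of $M_\nu$ has dimension
$O(\rho_\nu)$. Apply the exact functor of Example \ref{ultra} in each degree. It commutes
with Koszul homology, so it produces an $S$-module over $\cR_\omega$ with table
$\beta_\Lambda$. Proposition \ref{recover} finishes the proof.
\end{proof}

Now let $R$ be the coordinate ring of $\pnk$ with $k\ge2$. We regard $S$ as a subring of
$R$ by taking two variables from each of the first two factors, and we regard $\Z^2$ as a
subgroup of $\Z^k$.

\begin{proposition}\label{products}
We have $\beta_\Lambda\in B(R)$ if and only if $\Lambda$ has a non-zero
finite-dimensional representation over $\kk$. If this holds, $\kk$ is infinite, and the
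product is $\pr^2\times\pr^2$, then a multiple of $\beta_\Lambda$ is the Betti table over
$R$ of a maximal Cohen--Macaulay $R/I_{\mathbb X}$-module, where $\mathbb X$ is a finite
set of reduced points.
\end{proposition}

\begin{proof}
The modules $M$ and $M\otimes_SR$ have the same table, which gives one implication. For
the other we may assume that $\kk$ is algebraically closed. Indeed, a representation over
$\overline\kk$ is defined over a finite extension, and we can restrict scalars.

Let $N$ be an $R$-module with table $\rho\beta_\Lambda$. By \eqref{finite}, the numerator
of its Hilbert series is $(1-t_1)^2(1-t_2)^2q(t_1,t_2)$ for a polynomial $q$. So
$\operatorname{codim}N\ge4\ge\operatorname{pd}N$. Thus $N$ is Cohen--Macaulay of
codimension $4$, and its multidegree is a multiple of $t_1^2t_2^2$. This multidegree is a
positive combination of those of the associated primes, each of which is non-zero with
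non-negative coefficients. If a prime contains all variables of the $i$th factor, then its
multidegree is divisible by $t_i^{n_i+1}$ \cite[Chapter 8]{MS}.

So whenever $R$ has more variables of a given degree than $S$, no associated prime contains
them all, and some linear form of that degree is a non-zero divisor on $N$. Factoring it
out preserves the Betti table. Repeating this argument gives an $S$-module with table
$\rho\beta_\Lambda$, and Theorem \ref{main} applies.

For the last assertion we use Hartshorne's distraction \cite{Ha}. Let $M$ be the
$\N^4$-graded module of Proposition \ref{construct}, and write $R=S[x_2,y_2]$. Put
$(\xi_1,\ldots,\xi_4)=(x_0,x_1,y_0,y_1)$ and
$(\zeta_1,\ldots,\zeta_4)=(x_2,x_2,y_2,y_2)$. Choose distinct
$\alpha_0,\alpha_1,\ldots\in\kk$, and for $a\in\N^4$ set
$[a]=\prod_i\prod_{j<a_i}(\xi_i-\alpha_j\zeta_i)$. In the minimal resolution of $M$, replace
each entry $\lambda\xi^{b-a}$ between generators of degrees $b$ and $a$ by
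$\lambda[b]/[a]$. The result is a complex which reduces to the original one modulo
$x_2,y_2$. So it minimally resolves a module $M'$ with the same table, and $M'$ is free of
rank $\dim_\kk M$ over $\kk[x_2,y_2]$.

In the chart $x_2=y_2=1$, the sheaf of $M'$ has length $\dim_\kk M$. At the point
$(\alpha_{u_1},\ldots,\alpha_{u_4})$, the generators of degree at most $u$ span a direct
summand of the evaluated complex. After rescaling, this summand is the part of degree $u$ of
the resolution of $M$. So the fibre of $M'$ at this point has dimension at least
$\dim M_u$. These fibres account for the whole length, so the sheaf is a direct sum of
residue fields. Since $x_2y_2$ is a non-zero divisor on $M'$, the ideal of the reduced set
of these points annihilates $M'$.
\end{proof}

We use three results from group theory. Finitely generated linear groups are residually
finite \cite{Ma}. No algorithm decides whether a given word in a given finitely presented
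group has non-trivial image in some finite quotient \cite{Sl}. There is a finitely presented
solvable group with undecidable word problem \cite{Kh}.

\begin{corollary}\label{undecidable}
Let $R$ be the coordinate ring of $\pnk$ over any field, with $k\ge2$.
\begin{enumerate}
\item[$(i)$] No algorithm decides whether a given integer table lies in $B(R)$.
\item[$(ii)$] No algorithm decides whether a given integer table lies in
$\overline B(S)$.
\item[$(iii)$] Some integer table lies in $\overline B(R)$ but not in $B(R)$. Hence, in
some finite range of degrees, the cone of Betti tables is not polyhedral and the semigroup
of Betti tables is not finitely generated.
\item[$(iv)$] For two fields of different characteristics, neither of the cones $B(R)$
contains the other. The same holds for $\overline B(S)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $w$ be a word in a finitely presented group $\Gamma$. Let $\Lambda$ be obtained from
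the group ring $\Z\Gamma$ by adjoining non-commuting generators $a,b,a',b'$ and the
relation
\begin{equation}\label{unit}
a(w-1)b+a'(w-1)b'=1 .
\end{equation}

If $w$ survives in a finite quotient of order $\rho$, then it has at most $\rho/2$ cycles in
the regular representation. There $\rk(w-1)\ge\rho/2$, so \eqref{unit} can be solved.
Conversely, $w$ acts non-trivially in any non-zero finite-dimensional representation of
$\Lambda$, and then it survives in a finite quotient by \cite{Ma}. Proposition
\ref{products} and \cite{Sl} now give $(i)$.

Next let $\Gamma$ be the group of \cite{Kh}. If $w=1$, then $\Lambda=0$ has no approximate
representation. Suppose that $w\ne1$. Since $\Gamma$ is solvable, it has a F{\o}lner
sequence of finite subsets, say of sizes $\rho_\nu$. On each of them, extend the partially
defined left multiplication by each generator to a permutation. With $o(\rho_\nu)$
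exceptions, the points are fixed by every relator and moved by $w$. So
$\rk(w-1)\ge\rho_\nu/2-o(\rho_\nu)$, and \eqref{unit} can be solved up to rank
$o(\rho_\nu)$. By Theorem \ref{main}, $\beta_\Lambda\in\overline B(S)$ exactly when
$w\ne1$. This gives $(ii)$.

A finitely presented residually finite group has decidable word problem. So this $\Gamma$
contains some $w\ne1$ that is trivial in every finite quotient. For this word,
$\beta_\Lambda\in\overline B(S)\subseteq\overline B(R)$ and $\beta_\Lambda\notin B(R)$,
which gives $(iii)$.

For $(iv)$, the ring $\Z/p\Z$ has non-zero representations, exact or approximate, precisely
in characteristic $p$. The ring $\Z[1/p]$ has them precisely in the other characteristics.
\end{proof}

\begin{remark}
The second factor is essential in Lemma \ref{strands}$(iii)$, since any two line bundles on
$\pr^n$ have a non-zero map in one direction or the other. The undecidability also depends on
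allowing arbitrarily many generators, so it does not apply to the cyclic modules
$R/I_{\mathbb X}$ alone. We do not know whether the cone of cohomology tables of vector
bundles on $\popo$ is undecidable as well.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Be} A. Beilinson, Coherent sheaves on $\pr^n$ and problems of linear algebra,
Funct. Anal. Appl. 12 (1978).

\bibitem{BF} M. Boij, G. Fl{\o}ystad, The cone of Betti diagrams of bigraded Artinian
modules of codimension two, in: Combinatorial aspects of commutative algebra and algebraic
geometry, Abel Symp. 6, Springer, 2011.

\bibitem{BS1} M. Boij, J. S\"oderberg, Graded Betti numbers of Cohen--Macaulay modules and
the multiplicity conjecture, J. Lond. Math. Soc. 78 (2008).

\bibitem{BS2} M. Boij, J. S\"oderberg, Betti numbers of graded modules and the multiplicity
conjecture in the non-Cohen--Macaulay case, Algebra Number Theory 6 (2012).

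\bibitem{EE} D. Eisenbud, D. Erman, Categorified duality in Boij--S\"oderberg theory and
invariants of free complexes, J. Eur. Math. Soc. 19 (2017).

\bibitem{EES} D. Eisenbud, D. Erman, F.-O. Schreyer, Tate resolutions for products of
projective spaces, Acta Math. Vietnam. 40 (2015).

\bibitem{EFW} D. Eisenbud, G. Fl{\o}ystad, J. Weyman, The existence of equivariant pure
free resolutions, Ann. Inst. Fourier 61 (2011).

\bibitem{ES} D. Eisenbud, F.-O. Schreyer, Betti numbers of graded modules and cohomology of
vector bundles, J. Amer. Math. Soc. 22 (2009).

\bibitem{Er} D. Erman, The semigroup of Betti diagrams, Algebra Number Theory 3 (2009).

\bibitem{ErS} D. Erman, S. Sam, Questions about Boij--S\"oderberg theory, Proc. Sympos.
Pure Math. 95, Amer. Math. Soc., 2017.

\bibitem{Fl} G. Fl{\o}ystad, The linear space of Betti diagrams of multigraded Artinian
modules, Math. Res. Lett. 17 (2010).

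\bibitem{GMR} S. Giuffrida, R. Maggioni, A. Ragusa, On the postulation of $0$-dimensional
subschemes on a smooth quadric, Pacific J. Math. 155 (1992).

\bibitem{Go} K. Goodearl, Von Neumann regular rings, Pitman, 1979.

\bibitem{GVT} E. Guardo, A. Van Tuyl, Arithmetically Cohen--Macaulay sets of points in
$\popo$, Springer, 2015.

\bibitem{HVT} H. T. H\`a, A. Van Tuyl, The regularity of points in multi-projective spaces,
J. Pure Appl. Algebra 187 (2004); arXiv:math/0211263.

\bibitem{Ha} R. Hartshorne, Connectedness of the Hilbert scheme, Publ. Math. IH\'ES 29
(1966).

\bibitem{Kh} O. Kharlampovich, A finitely presented solvable group with unsolvable word
problem, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).

\bibitem{KPY} L. K\"uhne, R. Pendavingh, G. Yashfe, Von Staudt constructions for
skew-linear and multilinear matroids, Comb. Theory 3 (2023).

\bibitem{KY1} L. K\"uhne, G. Yashfe, Representability of matroids by $c$-arrangements is
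undecidable, Israel J. Math. 252 (2022).

\bibitem{KY2} L. K\"uhne, G. Yashfe, On entropic and almost multilinear representability of
matroids, arXiv:2206.03465.

\bibitem{Ma} A. Malcev, On isomorphic matrix representations of infinite groups, Mat. Sb. 8
(1940).

\bibitem{MS} E. Miller, B. Sturmfels, Combinatorial commutative algebra, Springer, 2005.

\bibitem{STZ} V. Shende, D. Treumann, E. Zaslow, Legendrian knots and constructible
sheaves, Invent. Math. 207 (2017).

\bibitem{SVT} J. Sidman, A. Van Tuyl, Multigraded regularity: syzygies and fat points,
Beitr\"age Algebra Geom. 47 (2006).

\bibitem{Sl} A. Slobodskoi, Unsolvability of the universal theory of finite groups, Algebra
i Logika 20 (1981).

\end{thebibliography}

\end{document}
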